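\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Ex}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\g}{\mathfrak g}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{Def}{Definition}[section]

\begin{document}

\title[Yang-Mills with Gibbs data]{\bf The Gibbs measure for the Yang-Mills equation in 2+1 dimensions: continuum limit and triviality of the flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

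\begin{abstract}
We study the non-abelian Yang-Mills equation on the two-dimensional torus for data distributed according to its Gibbs measure, which lives at the scaling critical regularity. Measure and flow are defined by the Hamiltonian lattice approximation. We prove that the law of the gauge field, with the Gauss constraint imposed, converges to the Euclidean Yang-Mills measure, and that in the limit every Wilson loop is constant in time. So the invariant dynamics has a continuum limit, but this limit is trivial. The proof combines a Gaussian approximation in local Coulomb gauges with a normal form for the current of the high frequency waves.
\end{abstract}
\maketitle
\renewcommand{\thefootnote}{\fnsymbol{footnote}}
\footnotetext{\hspace{-1.5em}{\it 2020 Mathematics Subject Classification:} 35Q40, 35L70, 35R60, 81T13, 81T25}

\section{Introduction}

\noindent
Throughout, $\G$ is one of the groups $SU(d)$, $d\ge2$, or $SO(d)$, $d\ge3$, and $\g$ is its Lie algebra. A $\g$-valued potential $A_\alpha$ in $1+n$ dimensions has the curvature $F_{\alpha\beta}=\partial_\alpha A_\beta-\partial_\beta A_\alpha+[A_\alpha,A_\beta]$. With $D_\alpha=\partial_\alpha+[A_\alpha,\cdot\,]$, the Yang-Mills equation is $D^\alpha F_{\alpha\beta}=0$. We take $n=2$ and periodic boundary conditions. In the gauge $A_0=0$, and with $E_j=F_{0j}$, $B=F_{12}$, the equation becomes the constrained Hamiltonian system
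\begin{equation}\label{YM}
\partial_tA=E\,,\qquad \partial_tE=(-D_2B,D_1B)\,,\qquad D^jE_j=0\,,
\end{equation}
whose energy is $H=\frac12\int(|E|^2+|B|^2)\,dx$. The basic gauge invariant quantities are the Wilson loops, that is, class functions of the parallel transport around closed curves.

How rough may the data be? Scaling singles out $A\in H^s$ with $s=\frac n2-1$. For $n=3$, Klainerman and Machedon \cite{KM} solved the problem in the energy space by means of a null structure, and Tao \cite{T} reached $s>\frac34$ for small data. The Lorenz gauge was treated by Selberg and Tesfahun \cite{ST} and Tesfahun \cite{Te}, and then by Pecher \cite{P}, who obtained $s>\frac34$ for $n=3$ and $s>\frac n2-\frac78$ for $n\ge4$; see \cite{P1} for a further improvement. For $n=4$ the critical space was reached by Krieger and Tataru \cite{KrT}. For $n=2$, Pecher \cite{P2} proved local well-posedness for $s>\frac34$, whereas the critical exponent is $s=0$.

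For $n=2$ there is a distinguished class of data at the critical exponent. Under the Gibbs measure, formally $e^{-H}\delta(D^jE_j)\,dA\,dE$, the curvature resembles white noise, so that $A$ should lie in $H^s$ exactly for $s<0$. For scalar equations such measures have led to global flows beyond the reach of the deterministic theory, from Bourgain \cite{Bo} to Bringmann, Deng, Nahmod and Yue \cite{BDNY}. Bringmann \cite{B} obtained an invariant Gibbs measure for wave maps in one space dimension. The two-dimensional Euclidean Yang-Mills measure was constructed by Driver \cite{D}, Sengupta \cite{Se} and L\'evy \cite{L}, and realized as a random distribution by Chevyrev \cite{C}. Chevyrev and Shen \cite{CS} proved its invariance under the \emph{parabolic} stochastic flow, by passing to the limit in the lattice dynamics. For the hyperbolic Yang-Mills equation the probabilistic problem has been open in every dimension, see \cite{BC} and \cite{B}. The closest rigorous work is by Bringmann and Rodnianski \cite{BR}. They solved an abelian model without back reaction, and they showed that a probabilistic null form estimate fails for the Maxwell-Klein-Gordon system. As they point out, this obstructs a Picard iteration but does not decide the problem.

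Here we determine the continuum limit of the Gibbs dynamics of (\ref{YM}) in the standard gauge invariant approximation, that of Kogut and Susskind \cite{KoS}. First we show that the determinant produced by the Gauss constraint disappears in the limit, so that the gauge field converges in law to the Euclidean Yang-Mills field (Theorem \ref{Th1}). Then we show that the flow becomes trivial: each Wilson loop keeps its random initial value (Theorem \ref{Th2} and Corollary \ref{Cor}). Thus the scheme which works for the parabolic equation does not produce a wave dynamics. The statement is gauge invariant, so no choice of gauge or solution space can change it. Triviality results of another kind are known for scalar wave equations without renormalization \cite{OOR}.

The mechanism is known in physics from perturbation theory. Thermal fluctuations screen electric fields, and in a classical field theory the screening mass diverges with the cutoff. B\"odeker, McLerran and Smilga \cite{BMS} found the corresponding divergences in real time, and the analysis of Arnold, Son and Yaffe \cite{ASY} predicts that they slow down the long waves. In our setting, with $N$ lattice points per side, the current $J$ of the short waves satisfies schematically
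$$\partial_tJ=c\,(\log N)\,E+\text{divergence}+\text{cubic terms}\,.$$
If the last two terms could be dropped, $E$ would be the time derivative of a small quantity. There are three difficulties. The cubic terms are as large as the main term. The measure is not Gaussian and the coupling is not small. Finally, $E$ can only be tested against fields which depend on $A$ in a rough and nonlocal way. We remove the cubic terms by a normal form, in the spirit of Shatah \cite{Sh}. We do this in small squares, where a Coulomb gauge as in Uhlenbeck \cite{U} makes the fields almost Gaussian, and then we sum the local identities. The use of polynomial test functions for the generator is modelled on \cite{LQSY}.

Chapter 2 introduces the lattice system and states the results. Chapter 3 collects facts on the Euclidean measure and on gauges. In chapter 4 we prove Theorem \ref{Th1}. In chapter 5 the equation is rewritten in a local Coulomb gauge, and chapter 6 contains the estimates for the current. Theorem \ref{Th2} is proved in chapter 7. The construction of the Coulomb gauge is given in the appendix.

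\section{Main results}

Let $N$ be a large power of $2$, $a=1/N$ and $L=\log N$. Integrals over the lattice $(a\Z/\Z)^2$ are sums with weight $a^2$. Matrices carry the scalar product $\ang{X,Y}=\operatorname{Re}\tr X^*Y$, and $\pi$ is the orthogonal projection onto $\g$. To the edge from $x$ to $x+ae_i$ we attach $U_i(x)\in\G$, which stands for $e^{aA_i(x)}$, and $E_i(x)\in\g$. The ordered product of the $U_i$ along a path $\gamma$ is $U_\gamma$. A gauge transformation $h$ replaces $U_i(x)$ by $h(x)U_i(x)h(x+ae_i)^{-1}$ and $E_i$ by $\Ad h\,E_i$. Put
\begin{gather*}
T_iu(x)=\Ad U_i(x)\,u(x+ae_i)\,,\qquad D_i=a^{-1}(T_i-1)\,,\\
\Delta_U=D^*D\,,\qquad \curl_UE=D_1E_2-D_2E_1\,,\\
V(x)=U_1(x)U_2(x+ae_1)U_1(x+ae_2)^{-1}U_2(x)^{-1}\,,\qquad B=a^{-2}\pi V\,.
\end{gather*}
The Kogut-Susskind Hamiltonian $H=\frac12\int(|E|^2+a^{-4}|V-1|^2)$ yields the following version of (\ref{YM}):
\begin{equation}\label{KS}
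\partial_tU_i=aE_iU_i\,,\qquad \partial_tE=-\curl_U^*B\,,\qquad D^*E=0\,.
\end{equation}
The first two equations define a global flow which preserves $H$, $D^*E$ and the product $dU\,dE$ of Haar and Lebesgue measure.

Let $w(V)$ be the probability density on $\G$ proportional to $\exp(-|V-1|^2/2a^2)$. The Euclidean lattice measure $\mu$ is the probability measure proportional to $\prod_xw(V(x))\,dU$. The \emph{Gibbs measure} $\nu$ is the one proportional to $e^{-H}\delta(D^*E)\,dU\,dE$. This means that $U$ has the law
$$\varrho\,d\mu\,,\qquad \varrho=\text{const}\cdot(\det\Delta_U)^{-1/2}\,,$$
and that, given $U$, the field $E$ is a standard Gaussian vector in $\ker D^*$. It is the weak limit as $\eta\to0$ of the normalized invariant measures $\exp(-H-\eta^{-1}\int|D^*E|^2)\,dU\,dE$, and so it is invariant under (\ref{KS}).

\begin{theorem}\label{Th1}
Let $1\le p<\infty$. For large $N$ the function $(\det\Delta_U)^{-1/2}$ belongs to $L^p(\mu)$, and $\|\varrho-1\|_{L^p(\mu)}\to0$ as $N\to\infty$.
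\end{theorem}

A \emph{Wilson loop} is a function $W=\varphi(U_\gamma)$, where $\varphi$ is a smooth class function on $\G$ and $\gamma$ is a fixed closed polygon with dyadic rational vertices and sides parallel to the axes. We write $W(t)$ for its value along the solution of (\ref{KS}).

\begin{theorem}\label{Th2}
For every Wilson loop $W$ there is a constant $C$ such that for all large $N$ and all $t\in\mathbb R$
$$\|W(t)-W(0)\|_{L^2(\nu)}\le C\,(1+|t|)\,(\log N)^{-1/70}\,.$$
\end{theorem}

\begin{Cor}\label{Cor}
Let the data have the law $\nu$. For any Wilson loops $W_1,\dots,W_q$ and times $t_1,\dots,t_q$, the vector $(W_1(t_1),\dots,W_q(t_q))$ converges in law as $N\to\infty$. The limit does not depend on the times. It is the law of $(W_1,\dots,W_q)$ under the Euclidean Yang-Mills measure of the torus.
\end{Cor}
\begin{proof}[Proof of the Corollary]
By Theorem \ref{Th2} we may take all $t_i=0$, and by Theorem \ref{Th1} we may replace $\nu$ by $\mu$. Then Proposition \ref{known} below applies.
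\end{proof}

\noindent{\bf Remarks:} 1. The proof uses that $-\sum_b(\ad X_b)^2=c_\g\,\mathrm{Id}$ with $c_\g>0$, where $(X_b)$ is an orthonormal basis of $\g$. For the Maxwell equation $c_\g=0$, and white noise data evolve nontrivially.\\
2. The Corollary also holds for times $t_i=o((\log N)^{1/70})$. We have not optimized the exponent.\\
3. We make no claim about longer time scales, about approximations with nonlocal counterterms, or about $n\ge3$.

\medskip
We use the following notation. Constants may depend on $\G$, on $W$ and on Lebesgue exponents, but never on $N$. We write $X\lessapprox Y$ for $X\lesssim L^CY$. A quantity is \emph{negligible} if it is smaller than every power of $1/N$. The spatial $L^2$-norm is $\|\cdot\|$, the norm of $L^p(\nu)$ is $\|\cdot\|_p$, and HS stands for Hilbert-Schmidt. For $U=1$ the operators $T_i,D_i,D,\curl_U,\Delta_U$ are called $\tau_i,\partial_i,\nabla,\curl,\Delta$, so that $\Delta\ge0$. The symmetric difference quotient is $\partial_i^s$. On a square, $\Delta_D$ is the Dirichlet Laplacian (on plaquettes or on interior vertices) and $\Delta_{\rm Ne}$ is the Neumann Laplacian.

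\section{Preliminaries}

For a lattice rectangle $S$, the \emph{planar measure} $\mu_S$ is the Haar measure on the edges of $S$, weighted by $w(V)$ for each plaquette of $S$.

\begin{prop}\label{known}
(a) Under $\mu_S$, in the gauge with $U_2=1$ in $S$ and $U_1=1$ on the bottom side, the $V(x)$ are independent with density $w$. The edge variables of disjoint subrectangles are independent and have planar laws.\\
(b) If $n/N^2\to s>0$, the $n$-fold convolution $w^{*n}$ converges uniformly to the heat kernel of $\G$ at time $s$. Consequently the joint law of finitely many Wilson loops under $\mu$ converges to their law under the Yang-Mills measure. Moreover, on a square $S$ of side at most $\frac12$, the measure $\mu$ has a uniformly bounded density with respect to $\mu_S$.
\end{prop}
\begin{proof}
See \cite{D}, and also \cite{DN} for the local limit theorem. The two consequences follow because integration over the edges inside a face with $n$ plaquettes produces the weight $w^{*n}$.
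\end{proof}

By (a), the holonomies of the subrectangles $R\subset S$ which share a given full side with $S$ have the law of partial products of independent variables of density $w$. These variables differ from $1$ by a subgaussian amount $O(a)$, and their mean is $1+O(a^2)$. So the maximal form of Azuma's inequality gives, for area $|S|\le1$,
\begin{equation}\label{rect}
\mu_S\big(\max_R|U_{\partial R}-1|>\lambda|S|^{1/2}\big)\lesssim e^{-c\lambda^2}\,.
\end{equation}
The next lemma is a simple version of the dyadic gauge of Chevyrev \cite{C}.

\begin{lemma}\label{dyadic}
Let $S$ be a square of small dyadic side $r$, let $0\le b\le r^{-1/4}$ and $b_s=b+\log^4(1/s)$. Outside an event of $\mu_S$-probability $O(e^{-cb_r^2})$ there is a gauge with $U=e^{aA}$ and $|A|\lesssim Lb_a$ on $S$, in which the mean of $A$ over each dyadic subsquare of side $s\le(Lb_a)^{-2}$ is $O(b_s\log(1/s))$.
\end{lemma}
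\begin{proof}
We apply (\ref{rect}) with $\lambda=b_s$ to all dyadic subsquares of all sides $s$, and discard the exceptional events. We fix the gauge successively on the grids of mesh $s=r,r/2,\dots,a$. Write the transport along an edge of this grid as $e^{sA}$, and let $\rho_s$ be the maximum of $|A|$. For $s=r$ we make three sides trivial, so that $\rho_r\lesssim b_r$.

To pass from $s$ to $s/2$, choose the gauge at the midpoint of each edge so that both halves inherit its value of $A$. Choose the gauge at the centre of each square so that one of the four inner edges carries the mean of $A$ over the two parallel sides. By the bounds for the holonomies of the subsquares, the same is then true for the other three inner edges, up to $O(b_s+s\rho_s^2)$. So $\rho_{s/2}\le\rho_s+C(b_s+s\rho_s^2)$, and $\rho_s\lesssim b_s\log(1/s)$ by induction.

In the final gauge $|A|\le\rho_s$ on the boundary of a dyadic square of side $s$. For its subrectangles we have $U_{\partial R}=1+\oint_{\partial R}A+O(s^2L^2b_a^2)$. Hence the integral of $A$ along any lattice line across this square is $O(sb_s\log(1/s))$, which gives the last claim.
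\end{proof}

Fix a dyadic number
$$\ell\sim\exp(-(\log L)^2)\,,\qquad \varepsilon=a/\ell\,.$$
It is smaller than every power of $1/L$, while $\log(1/\ell)\sim(\log L)^2$. On the square $Q_y=y+[-\ell,\ell]^2$ we often use \emph{rescaled variables}: lengths and times are divided by $\ell$, and $E,B$ are multiplied by $\ell$. This preserves the $L^2$-norms of $E$ and $B$. The square becomes $Q=[-1,1]^2$ with mesh $\varepsilon$, and $U=e^{\ell\varepsilon A}$, so that $\ell$ is a small coupling constant. If $|A|,|\zeta|,|\nabla\zeta|\lessapprox1$, the gauge transformation $e^{\ell\zeta}$ acts by
\begin{equation}\label{gauge}
A\mapsto A-\nabla\zeta+\ell\,\mathcal N(A,\zeta,\nabla\zeta)\,,
\end{equation}
where $\mathcal N$ and its Lipschitz constant are $\lessapprox1$. This follows from Taylor's formula for $\log(e^Xe^Ye^{-X-Z})$, which vanishes for $Y=Z=0$.

Let $P$ be the orthogonal projection onto the gradients on $Q$. We call $U$ \emph{good at $y$} if there is a gauge transformation $h=h_y$ on $Q$, equal to $1$ at the centre, after which $U=e^{\ell\varepsilon A}$ with $|A|<L^7$ and $PA=0$. This is the \emph{Coulomb gauge at $y$}. The following proposition is proved in the appendix.

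\begin{prop}\label{Coulomb}
In rescaled variables the following holds.\\
(a) On the good set, $h$ is unique and smooth in $U$. If $U$ has a potential with $|A'|\lesssim L^5$ in some gauge on $Q$, then $U$ is good, $|A|\lesssim L^6$, and up to a constant rotation $A=A'-\nabla\zeta+O(\ell L^C)$ for some $\zeta$. This case occurs outside an event of $\mu_Q$-probability $O(e^{-cL^2})$.\\
(b) In Coulomb gauge $B=\curl A+O(\ell L^C)$ and $A=\curl^*\Delta_D^{-1}\curl A$. Under $\mu_Q$, restricted to the good set, the law of $B$ is bounded by a constant times the law of white noise.\\
(c) Along the flow, $A_0=\ell^{-1}(\partial_th)h^{-1}$ vanishes at the centre and satisfies $\nabla A_0=PE+\mathcal RE$, where $E$ is taken in Coulomb gauge and $\|\mathcal R(U)\|_{HS}\lessapprox\ell$.
\end{prop}

We need an approximate inverse of $\Delta$ with finite range. In rescaled variables let $\omega(\xi)^2\sim|\xi|^2$ be the symbol of $\Delta$, and define
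$$\Theta=\Big(\frac{\sin n\theta}{n\sin\theta}\Big)^{10},\qquad \sin^2\theta=\frac{\varepsilon^2\Delta}8\,,\qquad n=\Big\lfloor\frac1{100\varepsilon}\Big\rfloor\,,\qquad \Gamma=\frac{1-\Theta}\Delta\,.$$
These are polynomials in $\Delta$ of range at most $\frac1{20}$. Away from the boundary of $Q$ they therefore agree with the same polynomials in $\Delta_D$ or $\Delta_{\rm Ne}$. Their symbols are nonnegative and $O(\ang\xi^{-10})$, $O(\ang\xi^{-2})$, respectively. In particular $\Theta$ has a bounded Lipschitz kernel. By the usual bounds for the lattice Green function, $P$, $\nabla\Gamma$ and $\nabla^2\Gamma$ have norm $\lessapprox1$ on $L^\infty$. Every vector field satisfies
\begin{equation}\label{Hodge}
u=\Theta u+\nabla\Gamma\nabla^*u+\curl^*\Gamma\curl u\,.
\end{equation}

Finally we recall some facts on polynomials $F$ of bounded degree in a standard Gaussian vector $z$, see \cite{J}. All $L^p$-norms of $F$, and of the HS norms of its derivatives, are bounded by $C\|F\|_{L^2}$. Polynomials of degree two have exponential tails on this scale. One has $\operatorname{Var}F\le\Ex|\nabla F|^2$. For a polynomial vector field $u$ of degree $q$,
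\begin{equation}\label{Sk}
\Ex\,|\ang{z,u}-\operatorname{div}u|^2\le(q+1)\,\Ex|u|^2\,.
\end{equation}
The constants do not depend on the dimension.

\section{Proof of the convergence of the Gibbs measure}

The kernel of $e^{-t\Delta_U}$ is the expectation of $\Ad U_\gamma$ over the paths $\gamma$ of a random walk which jumps to each neighbour at rate $a^{-2}$. So it is dominated by the kernel for $U=1$. This is the diamagnetic inequality, cf. \cite{BFS}. We begin with the screening of the low modes.

\begin{lemma}\label{gap}
The lowest eigenvalue $\lambda_1$ of $\Delta_U$ satisfies $\mu(\lambda_1<cL)\lesssim e^{-cL^2}$. For every $p$ and large $N$ one has $\Ex_\mu\lambda_1^{-p}\le N^{C_p}$.
\end{lemma}
\begin{proof}
We work on $Q$ in Coulomb gauge. For a unit vector $v\in\g$, the expression $\|[\curl^*\Delta_D^{-1}B,v]\|^2$ is a nonnegative quadratic form in $B$ with trace $\sim L$ and bounded HS norm. For white noise $B$, the Laplace transform shows that it is smaller than half its trace with probability $O(e^{-cL^2})$. We use this for a net of mesh $L^{-7}$ on the unit sphere. By Propositions \ref{known} and \ref{Coulomb} we get $\|[A,v]\|^2\gtrsim L|v|^2$ for all $v$ and all $Q_y$, outside an event of probability $O(e^{-cL^2})$.

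Let $u=v+u'$ with $v$ constant and $u'$ of mean zero. Then $Du=\nabla u'+\ell[A,v]$, up to an error of norm $\lessapprox\ell\|u'\|+\ell^2|v|$. The two main terms are orthogonal, because $PA=0$. Thus $\|Du\|^2\gtrsim\|\nabla u'\|^2+\ell^2L|v|^2\gtrsim\ell^2L\|u\|^2$ on $Q$. Scaling back and summing over a covering of the torus gives the first claim.

If $\lambda_1\le\lambda\ll N^{-2}$, a normalized eigenfunction is parallel along paths of bounded length up to $O(\eta)$, where $\eta=N\lambda^{1/2}$. Take $q$ of the independent variables $V$ of Proposition \ref{known} (a). Then some unit vector $v$ satisfies $|\Ad V\,v-v|\lesssim\eta$ for all of them. For fixed $v$ each of these conditions has Haar measure $O(\eta)$, since $\g$ has trivial centre. As $w\le N^C$, a net of mesh $\eta$ gives $\mu(\lambda_1\le\lambda)\lesssim N^{Cq}\eta^{q-\dim\g}$. It remains to choose $q$ large.
\end{proof}

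For $a^3\le t\le L^{-1/2}$ choose a dyadic number $r\sim(\sqrt t+a)\log^2(1/t)$. For a rectangle $R$ with sides $r$ or $2r$ let $Z_t(R,U)=\tr e^{-t\Delta_U^R}$, where $\Delta_U^R$ has Dirichlet conditions outside $R$. By the diamagnetic inequality $0\le Z_t\lesssim\log^4(1/t)$.

\begin{lemma}\label{trace}
Outside an event of planar probability $O(\exp(-c\log^8(1/t)))$, the trace $Z_t(R,U)$ differs from a constant by at most $r^{3/2}$.
\end{lemma}
\begin{proof}
If $U=e^{aA}$ on $R$, then
\begin{equation}\label{PB}
0\le Z_t(R,1)-Z_t(R,U)\le t\tr\big(e^{-t\Delta^R}(\Delta_U^R-\Delta^R)\big)\lesssim r^2\sup|A|^2\,.
\end{equation}
Here we used the convexity of $X\mapsto\tr e^{X}$ and $\tr(1-\Ad e^{aA})=O(a^2|A|^2)$. We apply Lemma \ref{dyadic} with $b=0$ in a concentric square of side $4r$, and get $|A|\lesssim L^5$. If $r\le L^{-30}$, the claim follows from (\ref{PB}). So let $r>L^{-30}$. We show that the short waves act on $\Delta_U$ like a constant mass. Dyadic squares of side $\ell^2$ will be called cells.

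1. We decompose $A$ by (\ref{Hodge}), at scale $\ell$, and remove the gradient by (\ref{gauge}). The new potential is
$$A^{lo}+A^{hi}\,,\qquad A^{lo}=\Theta A+O(\ell L^C)\,,\qquad A^{hi}=\curl^*\Gamma\curl A\,.$$
The cell means of $A$ are $O((\log L)^{10})$, and the kernel of $\Theta$ is Lipschitz at scale $\ell$. So $|A^{lo}|\lesssim(\log L)^{10}$, and $A^{lo}$ is constant on each cell up to $O(\ell L^C)$. In the original variables $A^{hi}=\curl^*\psi$ with $|\psi|\lessapprox\ell$, and $|A^{hi}|\lessapprox1$.

2. Take the Coulomb gauge at a point of a given cell. By Proposition \ref{Coulomb}, on this cell $A^{hi}$ equals $Y=\curl^*\Gamma B$, up to a constant rotation and $O(\ell L^C)$. If $B$ is white noise, then $Y$ is stationary with spectral density $O(\ang\xi^{-2})$, and $-\sum_i(\ad Y_i)^2$ has a scalar expectation $\mathfrak m^2$. The cell means of $Y$ and of $-\sum_i(\ad Y_i)^2-\mathfrak m^2$ then have variance $O(\log^2(1/\ell))$. By Proposition \ref{Coulomb} (b) they are at most $(\log L)^{12}$ in all cells, outside an event of probability $O(\ell^{-4}\exp(-c(\log L)^{10}))$. This is admissible, as $\log(1/t)\sim\log L$.

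3. For $u$ supported in $R$ and any potential with $|A|\lessapprox1$, Taylor's formula gives
$$\|Du\|^2=\|\nabla u\|^2-\sum_i\int\big(2\ang{u,[A_i,\partial_iu]}+\ang{u,(\ad A_i)^2u}\big)+O(aL^C\|u\|_{H^1}^2)\,.$$
We compare this for $A^{lo}+A^{hi}$ and for $A^{lo}$. If $u_1,\dots,u_4$ are the values of $u$ around a plaquette, then $\sum_k[u_k,u_{k+1}]=[u_1-u_3,u_2-u_4]$. So the curl of $[u,\nabla u]$ is $O(|\nabla u|^2)$, and the term linear in $A^{hi}=\curl^*\psi$ is $\lessapprox\ell\|\nabla u\|^2$. In the quadratic term we replace the coefficient by its cell mean, at a cost $\lessapprox\ell^2\|u\|^2_{H^1}$. With $U'=e^{aA^{lo}}$, steps 1 and 2 give
$$\pm\big(\Delta_U^R-\Delta_{U'}^R-\mathfrak m^2\big)\le\ell^{1/2}\Delta_{U'}^R+(\log L)^C$$
in the new gauge. The min-max principle and (\ref{PB}) for $U'$ now imply
$$Z_t(R,U)=e^{-t\mathfrak m^2}Z_t(R,1)+O\big((r^2+\ell^{1/2})(\log L)^C\big)\,.$$
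The error is less than $r^{3/2}$, since $L^{-30}<r\le L^{-1/5}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1}]
Up to terms independent of $U$, we have $\log\varrho=\frac12\int_0^\infty\tr e^{-t\Delta_U}\frac{dt}t$. We split the integral into three parts.

1. $t\le a^3$. A closed path with nontrivial holonomy has at least four steps. So the trace differs from its value at $U=1$ by $O(N^2(t/a^2)^4)$, which contributes $O(a^2)$.

2. $t\ge L^{-1/2}$. Call this part $Y'$. We have $\tr e^{-t\Delta_U}\lesssim(1+t^{-1})e^{-t\lambda_1/2}$. So $Y'=o(1)$ if $\lambda_1\ge cL$, and always $0\le Y'\lesssim L^{1/2}+\log(2+\lambda_1^{-1})$. By Lemma \ref{gap} and H\"older's inequality, $e^{Y'}\to1$ in every $L^p(\mu)$.

3. $a^3\le t\le L^{-1/2}$. We partition the vertices into squares of side $r$. We give the blocks $R$ of $2\times2$ and of $1\times1$ squares the sign $+$, and those of $2\times1$ and $1\times2$ squares the sign $-$. If a path lies in some block, then the signs of all blocks containing it add up to $1$. The other paths have diameter at least $r$. Splitting them at time $t/2$, we see that they contribute $O(t^{-1}\exp(-c\log^2(1/t)))$ to the trace. So, up to a constant and a uniform error $o(1)$, this part equals
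$$Y=\frac12\int_{a^3}^{L^{-1/2}}Y_t\,\frac{dt}t\,,\qquad Y_t=\sum_R\pm\bar Z_t(R)\,,$$
where $\bar Z_t$ is $Z_t$ minus its planar expectation.

Fix $p\in\mathbb R$. For $|\lambda|\lesssim|p|\log^2(1/t)$ and $N\ge N(p)$, Lemma \ref{trace} bounds the planar expectation of $e^{\lambda\bar Z_t}$ by
$$1+C\lambda^2r^3+C\exp\big(C|\lambda|\log^4(1/t)-c\log^8(1/t)\big)\le1+r^{5/2}\,.$$
The $O(r^{-2})$ blocks fall into a bounded number of families, each consisting of disjoint blocks in one square of side $\frac12$. By H\"older's inequality and Proposition \ref{known} we obtain $\Ex_\mu\exp(p\log^2(1/t)Y_t)\le C_0$, where $C_0$ does not depend on $p$. The measure $dt/(2t\log^2(1/t))$ has mass less than $1$ on our interval, so Jensen's inequality gives $\Ex_\mu e^{pY}\le C_0+1$. As $p$ is arbitrary, $Y\to0$ in probability and $e^Y\to1$ in every $L^p(\mu)$. The theorem follows.
\end{proof}

By Theorem \ref{Th1} and Cauchy-Schwarz, estimates for moments carry over from $\mu$ to $\nu$. In particular, for rectangles with sides at most $\frac12$,
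\begin{equation}\label{area}
\|U_{\partial R}-1\|_p\lesssim|R|^{1/2}\,.
\end{equation}

\section{Reformulation of the problem in a local Coulomb gauge}

Outside an event of negligible $\nu$-probability, $\Delta_U\ge1$ and $U$ is good at every $y$, with $|A|\le\frac12L^7$. We tacitly multiply each function of the fields in Coulomb gauge by a Lipschitz cutoff in $L^{-7}\sup|A|$, which is $1$ on $[0,\frac12]$ and $0$ beyond $\frac34$. These functions are then defined everywhere. They and their first derivatives are bounded by powers of $N$ and $1+\|E\|$. So the exceptional event contributes only negligible errors, which we omit.

In this chapter and the next we use rescaled variables and the Coulomb gauge at a fixed point $y$. We regard $Q$ as a subset of $\T=(\varepsilon\Z/4\Z)^2$, extend $z=(B,E)$ by zero, and put $Q'=[-\frac12,\frac12]^2$.

From (\ref{KS}) one computes, before the change of gauge,
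$$(\partial_tV)V^{-1}=\ell\varepsilon^2\curl_UE+\ell\varepsilon(1-\Ad V)(T_2E_1+E_2)\,.$$
We insert $V=1+\ell\varepsilon^2B+O(\ell^2\varepsilon^2L^C)$ and $D_i=\partial_i+\ell\ad A_i\,\tau_i+O(\ell^2\varepsilon L^C)$. We also use $\varepsilon|B|\lessapprox1$, and $\pi(XY)=\frac12[X,Y]$ for $X,Y\in\g$. The change of gauge adds $\ell[A_0,z]$. Inside $Q$ this gives
\begin{equation}\label{eq}
\partial_tz=\mathcal Jz+\ell M(\A)z+\ell^2g\,,\qquad \mathcal Jz=(\curl E,-\curl^*B)\,,
\end{equation}
where $\A=(A,A_0,A_*)$ and
\begin{gather*}
M(\A)z=\big(c_AE+[A_0+A_*,B]\,,\,-c_A^*B+[A_0,E]\big)\,,\\
c_AE=[A_1,\tau_1E_2]-[A_2,\tau_2E_1]\,,\qquad A_*(E)=\tfrac\varepsilon2(E_1+E_2+\tau_2E_1+\tau_1E_2)\,.
\end{gather*}
The remainder $g(x)$ is a linear combination of neighbouring values of $z$, with coefficients $\lessapprox\varepsilon$ which depend only on $U$. Note that $M(\A)$ is antisymmetric.

Let $\mathcal H$ be the space of all pairs $(B,E)$ on $\T$ with $\nabla^*E=0$. We denote by $\|F\|_0$ the $L^2$-norm with respect to the standard Gaussian measure on $\mathcal H$.

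\begin{Def}
A polynomial $F(z)$ with coefficients $O(N^C)$ is \emph{localized} in a square if all coefficients which involve a point outside that square are negligible. It is \emph{admissible} if it has degree at most $3$, is localized in $[-\frac14,\frac14]^2$, and does not change when a gradient is added to $E$.

We write $X=\OO(\eta)$ if, for $D^*E=0$ and up to a negligible error, $X$ equals a polynomial in $E|_Q$ with $U$-dependent coefficients which satisfies $\|X\|_p+\|\nabla_EX\|_p\lesssim\eta$ for all $p<\infty$.
\end{Def}

We replace $z$ by an element of $\mathcal H$. The field $E'=E-\nabla\Delta_D^{-1}\nabla^*E$ is divergence free inside $Q$. By the Gauss constraint,
\begin{equation}\label{Gauss}
E-E'=\mathcal R'E\,,\qquad \mathcal R'=\nabla\Delta_D^{-1}(\nabla^*-D^*)\,,\qquad\|\mathcal R'\|_{HS}\lessapprox\ell\,.
\end{equation}
On $[-\frac34,\frac34]^2$ we write $E'=\curl^*\psi$ with $\psi$ of mean zero, and we multiply $\psi$ by a fixed cutoff function. This gives a divergence free field $\tilde E$ on $\T$ which equals $E'$ near $Q'$. The map $E\mapsto\tilde E$ is linear and bounded on $L^2$. Put $\tilde z=(B,\tilde E)\in\mathcal H$. An admissible polynomial and its gradient take the same values at $z$ and $\tilde z$, up to negligible errors.

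\begin{lemma}\label{dom}
If $F$ has bounded degree and is localized in $Q'$, then $F(\tilde z)=\OO(\|F\|_0)$.
\end{lemma}
\begin{proof}
We may write $E=\Xi-D\phi$, where $\Xi$ is white noise independent of $U$ and $\phi=\Delta_U^{-1}D^*\Xi$. In the original variables $\Delta_U^{-1}\le2(\Delta_U+1)^{-1}$. So the diamagnetic inequality bounds the conditional variance of $\phi(x)$ by $CL$. Hence on $Q$
\begin{equation}\label{e}
D\phi=\nabla\phi+e\,,\qquad \Ex(\|e\|^2\,|\,U)\lessapprox\ell^2\,.
\end{equation}
Extend $B$ and $\Xi$ from $Q$ to $\T$ by independent white noises. Let $B^0$ be the first extension, and let $E^0$ be the divergence free part of the second. By Theorem \ref{Th1} and Propositions \ref{known} and \ref{Coulomb}, the $L^p$-norm of a function of $z^0=(B^0,E^0)$ is bounded by a constant times its Gaussian $L^{2p}$-norm.

Inside $Q$ the field $u=E'-E^0$ satisfies $\nabla^*u=0$ and $\curl u=-\curl e$. By (\ref{Hodge}), $u=\Theta u-\curl^*\Gamma\curl e$ on $[-\frac34,\frac34]^2$. Given $U$, the field $u$ is a bounded linear image of white noise, and $\|\Theta\|_{HS}\lesssim1$. So the $L^2$-norm of $u$ on this square has bounded moments. Cutting off its stream function, we obtain $\tilde z=z^0+z^1$ on $Q'$, where $z^1\in\mathcal H$ has bounded moments. Now expand $F(z^0+z^1)$ and its gradient in $\mathcal H$ in powers of $z^1$, and use H\"older's inequality.
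\end{proof}

The linear part of $\A$ is essentially $\A^\sharp z=(\curl^*\Gamma B,0,A_*(E))$. This is a multiplier with symbol $O(\ang\xi^{-1})$. For an operator $M$ let $\mathcal D_MF=\ang{\nabla F,Mz}$, and put
$$\LL_0F=\mathcal D_{\mathcal J}F\,,\qquad \LL_1F=\ang{\nabla F,M(\A^\sharp z)z}\,.$$

\begin{lemma}\label{L1}
Let $F$ be admissible and $M$ antisymmetric. Then $\|\mathcal D_MF\|_0\lesssim\|M\|\,\|F\|_0$ and $\|\LL_1F\|_0\lesssim L^{1/2}\|F\|_0$.
\end{lemma}
\begin{proof}
Since $\nabla F\in\mathcal H$, we may compress $M$ to $\mathcal H$. Then $\mathcal D_M$ generates rotations of $\mathcal H$. It is antisymmetric and preserves the $q$-th Wiener chaos, where its norm is at most $q\|M\|$.

Let $(e_n)$ be an orthonormal basis of $\mathcal H$ consisting of real Fourier modes of frequency $\xi_n$, each with values in one line of $\g$. Let $z_n$ be the coordinates and $M_n=M(\A^\sharp e_n)$. Then $\|M_n\|\lesssim\ang{\xi_n}^{-1}$. Also $M_ne_n=0$, because all brackets vanish, so $\mathcal D_{M_n}$ commutes with $\partial/\partial z_n$ and its adjoint. As $z_n$ is the sum of these two operators,
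$$\LL_1=\sum_nz_n\mathcal D_{M_n}=\LL_+-\LL_+^*\,,\qquad \LL_+=\sum_n(\partial/\partial z_n)^*\mathcal D_{M_n}\,.$$
The operator $\LL_+$ maps each chaos to the next one. By (\ref{Sk}) its squared norm there is $\lesssim\sum_n\|M_n\|^2\lesssim L$.
\end{proof}

\begin{prop}\label{gen}
If $F$ is admissible, then along the flow
$$\partial_tF(z)=(\LL_0F)(z)+\ell\,(\LL_1F)(\tilde z)+\ell\,\OO(\|F\|_0)\,.$$
\end{prop}
\begin{proof}
We use Proposition \ref{Coulomb} (b), (c) and the identities $P=\nabla\Delta_{\rm Ne}^{-1}\nabla^*$ and $\Delta^{-1}=\Gamma+\Theta\Delta^{-1}$. On $Q'$ they give
$$\A=\A^\sharp\tilde z+r+\ell r'+(0,0,A_*(\mathcal R'E))\,.$$
Here $r$ has the $A$-component $\curl^*\Theta\Delta_D^{-1}B$ and the $A_0$-component $\Theta\Delta_{\rm Ne}^{-1}\nabla^*E$. The $A$-component of $\ell r'$ is $\curl^*\Delta_D^{-1}(\curl A-B)$. Its $A_0$-component is the sum of $\Gamma(\nabla^*-D^*)E$ and a primitive of $\mathcal RE$. From both $A_0$-components we subtract the value at the centre.

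The eigenfunctions of $\Delta_D$ and $\Delta_{\rm Ne}$ are products of sines and cosines. So each component of $r$ is a series $\sum r_nm_n(x)$ over $n\in\Z^2$, $|n|\lesssim\varepsilon^{-1}$, with fixed functions $|m_n|\le1$. Because of the factor $\Theta$, the sum $\sum\ang n^4(|r_n|^2+\|\nabla_Er_n\|^2)$ has bounded moments. For $r'$ the same sum with the weight $\ang n^2$ has moments $\lessapprox1$. Now
$$\ang{\nabla F,M(r)\tilde z}=\sum_nr_nF_n(\tilde z)\,,$$
where $F_n(\tilde z)=\OO(\|F\|_0)$ by Lemmas \ref{L1} and \ref{dom}. By Cauchy-Schwarz in $n$ this is $\OO(\|F\|_0)$. In the same way $\ell r'$ contributes $\OO(\ell L^C\|F\|_0)$.

The remaining terms of (\ref{eq}) are
$$\ell^2g'=\ell^2g+\ell M(\A)(0,\mathcal R'E)+\ell\,([A_*(\mathcal R'E),B],0)\,.$$
We have $|A|+\varepsilon|B|\lessapprox1$, and $A_0(x)$ is a linear functional of $E$ of norm $\lessapprox1$. By (\ref{Gauss}), both $\|g'\|$ and the operator norm of $\nabla_Eg'$ have moments $\lessapprox1$. So $\ang{\nabla F,g'}=\OO(L^C\|F\|_0)$, which is sufficient because $\ell L^C\le1$.
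\end{proof}

\section{Proof of the estimates for the current}

Let $\chi\ge0$ be a smooth function supported in $[-\frac1{10},\frac1{10}]^2$, normalized by $\int\chi=1$. Let $k=N^{2/3}$. For $j\in\{1,2\}$ and $v\in\g$, $|v|\le1$, define
\begin{gather*}
\mathcal T=\chi\,\ad v\;\partial_j^s(\Delta+k^2)^{-2}\,,\\
J^E=\lambda^{-1}\ang{\curl E,\mathcal T\curl E}\,,\qquad J^B=\lambda^{-1}\ang{B,\mathcal T\Delta B}\,,\qquad J=J^E+J^B\,.
\end{gather*}
This is the current of the waves with frequency above $k$, divided by $\lambda=-2c_\g\kappa$, where
$$\kappa=\frac1{16}\sum_\xi\frac{\sin^2(\varepsilon\xi_1)}{\varepsilon^2}\,\frac{\omega(\xi)^2\,\Gamma(\xi)}{(\omega(\xi)^2+k^2)^2}\sim\log\frac1{k\varepsilon}\sim L\,.$$
The sum runs over the frequencies of $\T$. We write $J=\lambda^{-1}(\ang{B,K_BB}+\ang{E,K_EE})$ with symmetric $K_B,K_E$. These operators have trace zero, norm $O(k^{-1})$ and HS norm $O(L^{1/2})$. Their kernels decay like $e^{-ck|x-x'|}$. So $J$ is admissible, even in $E$, and
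\begin{equation}\label{J}
\|J\|_0+\|J^E\|_0\lesssim L^{-1/2}\,.
\end{equation}

The linear flow almost conserves $J$. Indeed $\LL_0J=\lambda^{-1}\ang{B,[\mathcal T,\Delta]\curl E}$, and $[\chi,\Delta]$ equals $2\sum_i(\partial_i^s\chi)\partial^s_i$ plus a bounded operator. We move the multipliers to $B$. Each commutator with $\partial_i^s\chi$ gains a factor $(|\xi|+k)^{-1}$, so that
\begin{equation}\label{L0J}
\LL_0J=\sum_{i,l}\int\partial_i^s\chi\,\ang{[v,\mathcal B_{ijl}B],E_l}+\ang{B,K'E}\,,\qquad\|K'\|_{HS}\lesssim k^{-1}\,.
\end{equation}
Here $\mathcal B_{ijl}$ is $\pm2\lambda^{-1}(\Delta+k^2)^{-2}$ times three difference quotients. Its kernel has $L^2$-norm $O(L^{-1/2})$ and is negligible for $|x|\ge L^2/k$.

Similarly, $I=\lambda^{-1}\ang{\curl E,\mathcal TB}$ satisfies $\LL_0I=J^E-J^B+\lambda^{-1}\ang{B,[\mathcal T,\Delta]B}$. Both $I$ and the last term have Gaussian norm $O(k^{-1})$. By chapter 5,
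\begin{equation}\label{virial}
J=2J^E-\partial_tI+\OO(k^{-1})\,,\qquad I=\OO(k^{-1})\,.
\end{equation}

The following proposition is the main step.

\begin{prop}\label{NF}
There is an admissible polynomial $J'$, even in $E$ and linear in $v$, such that $\|J'\|_0\lesssim L^{-1}$ and
$$\big\|\LL_1J+\LL_0J'-\ang{\chi v,E_j}\big\|_0\lesssim L^{-1/4}\,.$$
\end{prop}
\begin{proof}
With $A=\curl^*\Gamma B$ we have
$$\LL_1J=2\lambda^{-1}\big(\ang{K_BB,c_AE}-\ang{c_AK_EE,B}+\ang{K_BB,[A_*,B]}\big)\,.$$
This is a cubic form $c(z,z,z)$, linear in $E$ and localized in $[-\frac15,\frac15]^2$.

{\bf A.} Its component in the first chaos is its expectation with respect to $B$. The second term has expectation zero, because the covariance of $A$ and $B$ is a multiple of the identity on $\g$. So has the third, because $K_B$ is symmetric and $\ad A_*$ is antisymmetric. In the first term we replace $K_B$ by $\mathcal T\Delta$. The difference has HS norm $O(k^{-1})$ and causes an error $\lessapprox k^{-1}$. We have
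$$c_AE=-[\partial_1^*\Gamma B,\tau_2E_1]-[\partial_2^*\Gamma B,\tau_1E_2]\,.$$
By parity in $\xi$, the covariance of $\partial_j^s(\Delta+k^2)^{-2}\Delta B(x)$ and $-\partial_l^*\Gamma B(x)$ is $\kappa\delta_{jl}\mathrm{Id}$. Moreover $\sum_b\ang{[v,X_b],[X_b,Y]}=-c_\g\ang{v,Y}$. By the choice of $\lambda$, the component in the first chaos is therefore $\ang{\chi v,E_j}$, up to an error $\lessapprox k^{-1}+\varepsilon$.

{\bf B.} The component in the third chaos is the Wick ordered form $C={:}c(z,z,z){:}$. We use a Fourier basis in which $\mathcal J$ is diagonal, with eigenvalues $\pm i\omega(\xi)$. The coefficients of $c$ are bounded by a constant times
\begin{equation}\label{coef}
L^{-1}\ang{\xi_1}^{-1}\ang{\xi_2}^{-1}\ang{\xi_1+\xi_2+\xi_3}^{-10}\,,
\end{equation}
where $\xi_1$ belongs to the argument of $K_B$ or $K_E$ and $\xi_2$ to that of $\A^\sharp$. This only gives $\|C\|_0\lesssim1$, so we average over the linear flow. Put
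\begin{gather*}
z_t=e^{t\mathcal J}(\Delta+L^4)^{-1}(\Delta B,\curl^*\curl E)\,,\\
J'=\frac12\int_{-1/L}^{1/L}\operatorname{sgn}(t)\,(1-L|t|)\;{:}c(z_t,z_t,z_t){:}\;dt\,.
\end{gather*}
The kernels of $(\Delta+L^4)^{-1}$ and, for $|t|\le1/L$, of $e^{t\mathcal J}$ are negligible at distances above $\frac1{100}$. So $J'$ is admissible. It is even in $E$, since $E\mapsto-E$ reverses $t$ and the sign of $c$. Clearly $\|J'\|_0\lesssim L^{-1}$.

An integration by parts in $t$ shows that $C+\LL_0J'$ arises from $C$ by multiplying the coefficients by the bounded factor
\begin{equation}\label{factor}
1-\Big(1-\frac{\sin(\Omega/L)}{\Omega/L}\Big)\prod_{i=1}^3\frac{\omega(\xi_i)^2}{\omega(\xi_i)^2+L^4}\,,\qquad \Omega=\pm\omega(\xi_1)\pm\omega(\xi_2)\pm\omega(\xi_3)\,.
\end{equation}
Let $\xi$ be the larger and $\eta$ the smaller of $\xi_1,\xi_2$, and let $\theta$ be the angle between them. We sum the square of (\ref{coef}) over several regions.

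1. The region $|\xi_1+\xi_2+\xi_3|>L$ contributes $O(L^{-10})$.

2. Each of the regions $|\eta|<L^{10}$, $|\xi|<L|\eta|$ and $|\xi|>(\varepsilon L)^{-1}$ contains $O(L\log L)$ pairs of dyadic sizes. They contribute $O(L^{-1}\log L)$.

3. In the rest, the region $|\sin\theta|<C_1L^{-1/2}$ contributes $O(L^{-1/2})$.

4. In the remaining region we use $\nabla\omega(\xi)=\xi/|\xi|+O(\varepsilon^2|\xi|^2)$ and get
$$\omega(\xi_3)=\omega(\xi)+|\eta|\cos\theta+O(|\eta|/L)\,,\qquad\omega(\eta)=|\eta|+O(|\eta|/L)\,.$$
If $C_1$ is large, then for all signs $|\Omega|\ge|\eta|(1-|\cos\theta|)-O(|\eta|/L)\ge|\eta|/L\ge L^9$. So the factor (\ref{factor}) is $O(L^{-8})$.

Altogether $\|C+\LL_0J'\|_0^2\lesssim L^{-1/2}$.
\end{proof}

We apply Proposition \ref{gen} to $J$ and $J'$. With Lemmas \ref{dom}, \ref{L1} and (\ref{Gauss}) we obtain
\begin{equation}\label{local}
\partial_t(J+\ell J')=\LL_0J+\ell\ang{\chi v,E_j}+\ell X\,,\qquad X=\OO(L^{-1/4})\,.
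\end{equation}
All other terms of this identity are odd in $E$. Hence $\Ex(X|U)=0$.

\section{Proof of the triviality of the flow}

We return to the original variables, and denote by $\LL$ the derivative along the flow (\ref{KS}). Since $\nu$ is invariant, $\Ex\,\LL F=0$ for the functions considered here. The quantities of chapter 6 depend on $y$ and $j$, and linearly on $v$. We regard them as $\g^2$-valued functions $J_y$, $J'_y$, $X_y$, and so on.

Let $\sigma\sim L^{-1/35}$ be dyadic. We first regularize $W$ and its gradient.

\begin{lemma}\label{test}
There are a function $\Phi(U)$ and a $\g^2$-valued field $f(x)$, depending only on $U$, such that $|f|\lesssim\sigma^{-2}$ and
\begin{gather}
\|\Phi-W\|_2+\Big\|\LL\Phi-\int\ang{f,E}\Big\|_2\lesssim\sigma^{1/2}\,,\label{t1}\\
\|\Ad h_y(x)^{-1}f(y)-f(x)\|_4\lesssim\sigma^{-9}\ell\log(1/\ell)\qquad\text{for }x\in Q_y\,.\label{t2}
\end{gather}
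Moreover $\LL f(y)=\int\mathcal K(y,x)E(x)\,dx$, where $\mathcal K$ depends only on $U$ and
\begin{equation}\label{t3}
|\mathcal K(y,x)|+N^{-1/2}\|\LL\mathcal K(y,x)\|_4\lesssim\sigma^{-16}(|x-y|+a)^{-1}\,.
\end{equation}
\end{lemma}
\begin{proof}
1. Let $\rho$ be a probability density supported in $|u|\le\sigma$, with $\rho\lesssim\sigma^{-2}$ and $|\nabla\rho|\lesssim\sigma^{-3}$. Put $\Phi=\int\rho(u)\varphi(U_{\gamma+u})\,du$. A translation by $s$ along an axis changes the holonomy of $\gamma$, after transport to the old base point, by a bounded number of conjugated holonomies of rectangles of width $s$. By (\ref{area}) this change is $O(s^{1/2})$ in $L^p(\nu)$. So $\|\Phi-W\|_2\lesssim\sigma^{1/2}$.

We have $\LL\Phi=\int\ang{f^0,E}$ with the lattice line integral
$$f^0_i(x)=\oint_\gamma\rho(x-b)\,(\nabla\varphi)(U_{\gamma+x-b})\,db_i\,,$$
where the holonomy is based at $x$. We use the norm $|||f|||=\sup_x\|f(x)\|_4$, for which $T_i$ is an isometry. Then $|f^0|\lesssim\sigma^{-2}$, and the same argument gives $|||(T_i^n-1)f^0|||\lesssim\sigma^{-3}(na)^{1/2}$.

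2. Let $n_0=\sigma^7/a$. For dyadic $n<n_0$ define
$$\mathcal S_n=\tfrac14(1+T_1^n)(1+T_2^n)\,,\qquad f^{(n)}=\mathcal S_n\mathcal S_{2n}\cdots\mathcal S_{n_0/2}f^0\,,\qquad f=f^{(1)}\,,$$
and let $f^{(n_0)}=f^0$. The $\mathcal S_n$ are contractions. So $|||f-f^0|||\le\sum_n|||(\mathcal S_n-1)f^0|||\lesssim\sigma^{1/2}$. This proves (\ref{t1}), because the conditional covariance of $E$ is bounded by the identity.

By (\ref{area}), the commutator $[T_1^n,T_2^{n'}]$, applied to any of these fields, has norm $O(\sigma^{-2}a\sqrt{nn'})$. Since $(T_i^n-1)(T_i^n+1)=T_i^{2n}-1$, it follows that
$$|||(T_i^n-1)f^{(n)}|||\le\tfrac12|||(T_i^{2n}-1)f^{(2n)}|||+C\sigma^{-2}na\,.$$
We iterate this. Then we commute $T_i^n$ with $\mathcal S_1\cdots\mathcal S_{n/2}$, which costs $O(\sigma^{-2}na)$. The result is
$$|||(T_i^n-1)f|||\lesssim\sigma^{-2}na\,\big(\sigma^{-7}+\log(1/na)\big)\,.$$
Summing over binary digits, we obtain (\ref{t2}) with $h_y(x)$ replaced by the transport $U_\beta$ along a path $\beta$ from $y$ to $x$ with two sides. In rescaled variables $U_\beta h_y(x)^{-1}=1+\ell\int_\beta A+O(\ell^2L^C)$, where $A$ is the Coulomb potential. By the trace theorem, $\int_\beta\curl^*\Delta_D^{-1}B$ is a bounded functional of $B\in L^2$. So $\int_\beta A$ has bounded moments by Proposition \ref{Coulomb} (b), and (\ref{t2}) follows.

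3. The value $f(y)$ is the mean, over the lattice points $u\in[0,\sigma^7)^2$, of $f^0(y+u)$ transported along a staircase from $y$ to $y+u$. The steps are given by the binary digits of $u$, the smallest first. A step of $n$ edges stays within distance $O(na)$ of $y$, and it contains a given edge with probability $O(1/n)$. Differentiation of the staircase therefore contributes $O(\sigma^{-2}(|x-y|+a)^{-1})$ to $\mathcal K$.

Next we differentiate the loop $\gamma+y+u-b$ at its edge $b'+y+u-b$. For given $b,b'\in\gamma$ this edge lies at $x$ for at most one $u$. This contributes $O(\sigma^{-2}\sigma^{-14})$. Each summand of $\mathcal K$ is, apart from its weight, a smooth function of the transports along a path with $O(N)$ edges and bounded multiplicity. Given $U$, its time derivative is Gaussian with variance $O(N)$. This proves (\ref{t3}).
\end{proof}

Next we show that different squares are almost orthogonal. For a function $m\ge0$ let $\|m\|_*^2=\sum_q(\int_qm)^2$, where $q$ runs over a partition of the torus into squares of side $\ell$. Thus $\|1\|_*=\ell$ and $\int m\le\ell^{-1}\|m\|_*$.

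\begin{lemma}\label{sum}
Let $c_y$ depend only on $U$, and let $|c_y|\le m(y)$ with deterministic $m$.\\
(a) If $Y_y=\OO(\eta)$ for all $y$ and $F=\int\ang{c_y,Y_y}dy$, then $\|F-\Ex(F|U)\|_2\lesssim\eta\|m\|_*$.\\
(b) If also $\|\LL c_y\|_4\lesssim N^{1/2}m(y)$, then $\|\int\ang{c_y,J_y}dy\|_2\lesssim L^{-1/2}\|m\|_*$.
\end{lemma}
\begin{proof}
(a) Given $U$, the variance of $F$ is bounded by the expectation of $\|\nabla_EF\|^2$. The gradient of $Y_y$ is supported in $Q_y$. So the contributions of the squares $q$ have supports of bounded overlap, and the claim follows from Minkowski's inequality.

(b) Let $F=\int\ang{c_y,J_y}dy$ and $F^E=\int\ang{c_y,J_y^E}dy$. Given $U$, the fields $E$ and $D\phi$ in the proof of Lemma \ref{dom} are independent, and their sum is white noise. The operator $K_E$ has trace zero and annihilates gradients. So (\ref{e}) gives
$$\Ex(J_y^E|U)=-\lambda^{-1}\Ex(\ang{e,K_Ee}|U)=O(k^{-1})\,.$$
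By (a) and (\ref{J}) we get $\|F^E\|_2\lesssim L^{-1/2}\|m\|_*$.

Now we use (\ref{virial}), in which $\partial_t=\ell\LL$, and move $\LL$ to the other factors:
$$\Ex F^2=2\,\Ex FF^E+\ell\int\Ex\ang{\LL(Fc_y),I_y}\,dy+O\Big(k^{-1}\Big(\int m\Big)^2\Big)\,.$$
By (\ref{L0J}), Lemma \ref{L1} and Proposition \ref{gen} we have $\|\LL J_y\|_4\lesssim\ell^{-1}$. Hence $\|\LL F\|_2\lesssim N^{1/2}\int m$, and the middle term is $O(N^{1/2}k^{-1}(\int m)^2)$. This is $O(N^{-1/6}\ell^{-2}\|m\|_*^2)$, and (b) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th2}]
We define the corrector
$$\Psi=\ell^{-1}\int\ang{f(y),J_y+\ell J'_y}\,dy\,.$$
By (\ref{t3}) we have $\|\LL f(y)\|_4\lesssim\sigma^{-16}L^{1/2}$. So Lemma \ref{sum} (b) and Proposition \ref{NF} give $\|\Psi\|_2\lesssim\sigma^{-2}L^{-1/2}$. Put $\chi_\ell=\ell^{-2}\chi(\cdot/\ell)$. From (\ref{local}) we obtain $\LL\Psi=I_1+\dots+I_5$, where
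\begin{gather*}
I_1=\iint\chi_\ell(x-y)\ang{\Ad h_y(x)^{-1}f(y),E(x)}\,dx\,dy\,,\\
I_2=\ell^{-2}\int\ang{f,\LL_0J_y}\,dy\,,\qquad I_3=\ell^{-1}\int\ang{f,X_y}\,dy\,,\\
I_4=\int\ang{\LL f,J'_y}\,dy\,,\qquad I_5=\ell^{-1}\int\ang{\LL f,J_y}\,dy\,.
\end{gather*}

1. By (\ref{t1}) and (\ref{t2}), $\|I_1-\LL\Phi\|_2\lesssim\sigma^{1/2}$.

2. In $I_2$ we insert (\ref{L0J}). The term with $K'$ contributes $O(N^{-1/2})$. Let $\beta_{ijl}(x)$ be the value of $\mathcal B_{ijl}B$ at $x$, computed in the Coulomb gauge at $x$. Then $\|\beta_{ijl}(x)\|_4\lesssim L^{-1/2}$. We compare it with the value in the Coulomb gauge at $y$. In rescaled variables the transition function of the two gauges has Lipschitz constant $\lessapprox1$, we have $|B|\lessapprox\varepsilon^{-1}$, and the kernel satisfies $\int|x||\mathcal B_{ijl}(x)|\,dx\lessapprox k^{-2}$. So the value in the gauge at $y$ is $\Ad h_y(x)\beta_{ijl}(x)+O(N^{-1/4})$. Up to an error $O(N^{-1/5})$ in $L^2(\nu)$ it follows that
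\begin{gather*}
I_2=\sum_{i,j,l}\int\ang{[q_{ij},\beta_{ijl}],E_l}\,dx\,,\\
q_{ij}(x)=\int(\partial_i^s\chi_\ell)(x-y)\,\Ad h_y(x)^{-1}f_j(y)\,dy\,.
\end{gather*}
As $\partial_i^s\chi_\ell$ has integral zero, (\ref{t2}) gives $\|q_{ij}(x)\|_4\lesssim\sigma^{-9}\log(1/\ell)$. Hence $\|I_2\|_2\lesssim\sigma^{-9}L^{-1/2}(\log L)^2$.

3. Since $\Ex(X_y|U)=0$, Lemma \ref{sum} (a) gives $\|I_3\|_2\lesssim\sigma^{-2}L^{-1/4}$.

4. H\"older's inequality gives $\|I_4\|_2\lesssim\sigma^{-16}L^{1/2}L^{-1}$.

5. We write $I_5=\int\ang{E,u}\,dx$ with $u(x)=\ell^{-1}\int\mathcal K(y,x)^*J_y\,dy$. The function $m(y)=(|x-y|+a)^{-1}$ satisfies $\|m\|_*^2\lesssim\ell^2\log(1/\ell)$. By (\ref{t3}) and Lemma \ref{sum} (b),
$$\|u(x)\|_2\lesssim\sigma^{-16}L^{-1/2}\log L\,.$$
Given $U$, we apply (\ref{Sk}) on $\ker D^*$ to the quadratic vector field $\Pi u$, where $\Pi$ is the projection onto $\ker D^*$. Its divergence is linear in $E$. The coefficient is an integral over $y$ of terms $2\ell^{-1}\lambda^{-1}K_E\Pi\mathcal K(y,\cdot)^*$, which have norm $\lessapprox\ell^{-1}k^{-1}$. So $\|I_5\|_2\lesssim\sigma^{-16}L^{-1/2}\log L$.

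By the choice of $\sigma$ all these bounds are $O(\sigma^{1/2})$. Thus
$$\|W-\Phi\|_2+\|\Psi\|_2+\|\LL(\Phi-\Psi)\|_2\lesssim L^{-1/70}\,.$$
We integrate $\LL(\Phi-\Psi)$ along the flow. By the invariance of $\nu$,
$$\|W(t)-W(0)\|_2\le2\|W-\Phi\|_2+2\|\Psi\|_2+|t|\,\|\LL(\Phi-\Psi)\|_2\lesssim(1+|t|)L^{-1/70}\,.$$
This proves the theorem.
\end{proof}

\section{Appendix: Proof of Proposition \ref{Coulomb}}

\begin{proof}[Proof of (a)]
After a constant rotation, the given gauge transformation equals $1$ at the centre. By (\ref{gauge}) we have to solve
$$\nabla\zeta=P\big(A'+\ell\mathcal N(A',\zeta,\nabla\zeta)\big)\,,\qquad\zeta(0)=0\,.$$
The kernel of $P$ is $O((|x-x'|+\varepsilon)^{-2})$, so its norm on $L^\infty$ is $O(L)$. Hence the right side is a contraction on the ball $|\nabla\zeta|\le L^9$. Its fixed point gives $|A|\lesssim L^6$. Two Coulomb gauges of the same $U$ differ by $e^{\ell\zeta}$ with $\zeta(0)=0$ and $|\nabla\zeta|\lesssim L^7$. The same contraction shows that $\zeta=0$. Smoothness follows from the invertibility of the derivative computed below. The probability estimate is Lemma \ref{dyadic} with $b=L$.
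\end{proof}

\begin{proof}[Proof of (c)]
The good set is parametrized by the pairs $(h,A)$. Consider a variation $\delta A=\alpha$ with $P\alpha=0$, and $(\delta h)h^{-1}=\ell\zeta$ with $\zeta(0)=0$. Expressed in Coulomb gauge, it produces $(\delta U)U^{-1}=\ell\varepsilon E$ with
$$E=\frac{e^{\ell\varepsilon\ad A}-1}{\ell\varepsilon\ad A}\,\alpha+D\zeta=:(1+K)(\alpha+\nabla\zeta)\,.$$
The space of vector fields has dimension $O(\varepsilon^{-2})$, and the map $\nabla\zeta\mapsto\zeta$ has HS norm $O(L^{1/2})$. So $\|K\|_{HS}\lessapprox\ell$. Along the flow $\zeta=A_0$, and therefore $\nabla A_0=P(1+K)^{-1}E$. This is (c).
\end{proof}

\begin{proof}[Proof of (b)]
The condition $PA=0$ means that $A$ lies in the range of $\curl^*$, which gives the formula for $A$. Write $V=e^X$, so that $|X|\lessapprox\ell\varepsilon$. Since $\pi X^2=0$, the Campbell-Hausdorff formula gives
\begin{equation}\label{BA}
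B=\curl A+\ell\,q(A)+O(\ell^2\varepsilon L^C)\,,
\end{equation}
where $q(A)$ is a combination of commutators of the four values of $A$ around the plaquette. The derivative of the error with respect to $A$ obeys the same bound. Both $|V-1|^2$ and $|\pi V|^2$ equal $|X|^2+O(|X|^4)$. So the weight $\prod w(V)$ is a constant times $\exp(-\frac12\|B\|^2+o(1))$.

It remains to control two Jacobians. The part of $K$ which is linear in $A$ has trace zero, because $\tr\ad A=0$. The rest has trace $\lessapprox\ell^2$. Hence
$$\log|\det(1+K)|=\tr K+O(\|K\|_{HS}^2)=o(1)\,.$$
By (\ref{BA}), the derivative of the map $\curl A\mapsto B$ is $1+K_1\curl^*\Delta_D^{-1}$. Here $K_1$ is a nearest neighbour operator whose entries are sums of terms $\pm\frac\ell2\ad A$ and $O(\ell^2\varepsilon L^C)$. As $\|\curl^*\Delta_D^{-1}\|_{HS}\lesssim L^{1/2}$, the same argument shows that this Jacobian is $1+o(1)$ as well.

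Finally, (\ref{BA}) can be solved for $A$ by contraction in $L^\infty$. So $A\mapsto B$ is injective on $\{|A|<L^7\}$, and its image contains the set $\{|\curl^*\Delta_D^{-1}B|\le\frac12L^7\}$. This set has white noise probability at least $\frac12$. On the image, the law of $B$ has the density $c_N(1+o(1))$ with respect to white noise, for some constant $c_N$. Since its total mass is at most $1$, we conclude that $c_N\le3$.
\end{proof}

\begin{thebibliography}{999999}
\bibitem[ASY]{ASY} P. Arnold, D. Son and L. Yaffe: {\sl The hot baryon violation rate is $O(\alpha_w^5T^4)$}. Phys. Rev. D 55 (1997), 6264-6273.
\bibitem[BMS]{BMS} D. B\"odeker, L. McLerran and A. Smilga: {\sl Really computing nonperturbative real time correlation functions}. Phys. Rev. D 52 (1995), 4675-4690.
\bibitem[Bo]{Bo} J. Bourgain: {\sl Invariant measures for the 2D-defocusing nonlinear Schr\"odinger equation}. Comm. Math. Phys. 176 (1996), 421-445.
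\bibitem[B]{B} B. Bringmann: {\sl Invariant Gibbs measures for $(1+1)$-dimensional wave maps into Lie groups}. arXiv:2309.06261.
\bibitem[BC]{BC} B. Bringmann and S. Cao: {\sl A para-controlled approach to the stochastic Yang-Mills equation in two dimensions}. arXiv:2305.07197.
\bibitem[BDNY]{BDNY} B. Bringmann, Y. Deng, A. Nahmod and H. Yue: {\sl Invariant Gibbs measures for the three dimensional cubic nonlinear wave equation}. Invent. Math. 236 (2024), 1133-1411.
\bibitem[BR]{BR} B. Bringmann and I. Rodnianski: {\sl Well-posedness of a gauge-covariant wave equation with space-time white noise forcing}. arXiv:2302.14271.
\bibitem[BFS]{BFS} D. Brydges, J. Fr\"ohlich and E. Seiler: {\sl On the construction of quantized gauge fields. I}. Ann. Physics 121 (1979), 227-284.
\bibitem[C]{C} I. Chevyrev: {\sl Yang-Mills measure on the two-dimensional torus as a random distribution}. Comm. Math. Phys. 372 (2019), 1027-1058.
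\bibitem[CS]{CS} I. Chevyrev and H. Shen: {\sl Invariant measure and universality of the 2D Yang-Mills Langevin dynamic}. Comm. Pure Appl. Math. 79 (2026), 1973-2102.
\bibitem[DN]{DN} N. V. Dang and E. Nohra: {\sl The Yang-Mills measure on compact surfaces as a universal scaling limit of lattice gauge models}. arXiv:2602.08591.
\bibitem[D]{D} B. Driver: {\sl YM$_2$: continuum expectations, lattice convergence, and lassos}. Comm. Math. Phys. 123 (1989), 575-616.
\bibitem[J]{J} S. Janson: {\sl Gaussian Hilbert spaces}. Cambridge University Press, 1997.
\bibitem[KM]{KM} S. Klainerman and M. Machedon: {\sl Finite energy solutions of the Yang-Mills equations in $\mathbb R^{3+1}$}. Ann. of Math. 142 (1995), 39-119.
\bibitem[KoS]{KoS} J. Kogut and L. Susskind: {\sl Hamiltonian formulation of Wilson's lattice gauge theories}. Phys. Rev. D 11 (1975), 395-408.
\bibitem[KrT]{KrT} J. Krieger and D. Tataru: {\sl Global well-posedness for the Yang-Mills equation in 4+1 dimensions. Small energy}. Ann. of Math. 185 (2017), 831-893.
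\bibitem[LQSY]{LQSY} C. Landim, J. Quastel, M. Salmhofer and H.-T. Yau: {\sl Superdiffusivity of asymmetric exclusion process in dimensions one and two}. Comm. Math. Phys. 244 (2004), 455-481.
\bibitem[L]{L} T. L\'evy: {\sl Yang-Mills measure on compact surfaces}. Mem. AMS 166 (2003), no. 790.
\bibitem[OOR]{OOR} T. Oh, M. Okamoto and T. Robert: {\sl A remark on triviality for the two-dimensional stochastic nonlinear wave equation}. Stochastic Process. Appl. 130 (2020), 5838-5864.
\bibitem[P]{P} H. Pecher: {\sl Low regularity local well-posedness for the Yang-Mills equation in Lorenz gauge}. arXiv:1703.01949.
\bibitem[P1]{P1} H. Pecher: {\sl Low regularity well-posedness for the Yang-Mills system in Fourier-Lebesgue spaces}. arXiv:1911.05537.
\bibitem[P2]{P2} H. Pecher: {\sl Low regularity well-posedness for the Yang-Mills system in 2D}. arXiv:2010.06170.
\bibitem[ST]{ST} S. Selberg and A. Tesfahun: {\sl Null structure and local well-posedness in the energy class for the Yang-Mills equations in Lorenz gauge}. J. Eur. Math. Soc. 18 (2016), 1729-1752.
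\bibitem[Se]{Se} A. Sengupta: {\sl Gauge theory on compact surfaces}. Mem. AMS 126 (1997), no. 600.
\bibitem[Sh]{Sh} J. Shatah: {\sl Normal forms and quadratic nonlinear Klein-Gordon equations}. Comm. Pure Appl. Math. 38 (1985), 685-696.
\bibitem[T]{T} T. Tao: {\sl Local well-posedness of the Yang-Mills equation in the temporal gauge below the energy norm}. J. Diff. Equ. 189 (2003), 366-382.
\bibitem[Te]{Te} A. Tesfahun: {\sl Local well-posedness of Yang-Mills equations in Lorenz gauge below the energy norm}. Nonlin. Diff. Equ. Appl. 22 (2015), 849-875.
\bibitem[U]{U} K. Uhlenbeck: {\sl Connections with $L^p$ bounds on curvature}. Comm. Math. Phys. 83 (1982), 31-42.
\end{thebibliography}
\end{document}
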